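# The central limit theorem for φ-mixing sequences: sharp conditions and a counterexample to Ibragimov's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ibragimov conjectured that a strictly stationary φ-mixing sequence with finite variance satisfies the central limit theorem whenever the variance of its partial sums tends to infinity. We show that this is false, and we determine which additional hypotheses make it true. With only a second moment, the sharp mixing condition is $\sum_m\varphi(2^m)/\sqrt m<\infty$. With no mixing rate, the sharp moment condition is $\mathbb E X_0^2\exp(c\sqrt{\log^+|X_0|})<\infty$ for some $c>0$. The same thresholds hold for the invariance principle.

## 1. Introduction

El Machkouri, Volný and Wu [1] proved a central limit theorem (CLT) for stationary random fields with only a second moment. They replace mixing assumptions by summability of the physical dependence measure. Their conclusion becomes trivial when the variance grows more slowly than the number of terms. This regime is also the obstacle in the classical form of their question: does a second moment suffice under uniform mixing?

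Let $X=(X_k)_{k\in\mathbb Z}$ be strictly stationary. Put $S_n=X_1+\dots+X_n$, $\sigma_n^2=\mathbb ES_n^2$, and
$$\varphi(n)=\sup\{|\mathbb P(F\mid F^-)-\mathbb P(F)|:\ F^-\in\sigma(X_k,k\le0),\ \mathbb P(F^-)>0,\ F\in\sigma(X_k,k\ge n)\}.$$
Call $X$ **admissible** if
$$\mathbb EX_0=0,\qquad \mathbb EX_0^2<\infty,\qquad \sigma_n\to\infty,\qquad \varphi(n)\to0 .$$
Ibragimov conjectured (see [3]) that every admissible sequence satisfies the CLT, $S_n/\sigma_n\Rightarrow N(0,1)$. Iosifescu [5] conjectured the invariance principle: $S_{\lfloor nt\rfloor}/\sigma_n$ converges in $D[0,1]$ to standard Brownian motion.

### Previous results

- Ibragimov proved the CLT when $\mathbb E|X_0|^{2+\delta}<\infty$ [2]. He also proved it when $\sum_m\rho(2^m)<\infty$, where $\rho$ is the maximal correlation coefficient [4]. This covers $\sum_m\varphi(2^m)^{1/2}<\infty$, and for reversible sequences it covers $\sum_m\varphi(2^m)<\infty$.
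- Peligrad [7] proved the invariance principle under the Lindeberg condition, hence whenever $\liminf\sigma_n^2/n>0$. See [9] for regularly varying tails and Utev [10] for triangular arrays.
- Herrndorf [6] showed that an admissible sequence with $\liminf\sigma_n^2/n=0$ would refute Iosifescu's conjecture.
- For ρ-mixing sequences, Peligrad [8] and Bradley [11] found the trade-off between moments and mixing rates, recently refined by Matsui [13]. It is governed by the partial sums of $\sum_m\rho(2^m)$.

### New results

For a nonincreasing function $b:\mathbb N\to[0,1]$ put
$$\Phi_b(x)=\sum_{1\le m\le\log_2x}\frac{b(2^m)}{\sqrt m},$$
with $\Phi_b(x)=0$ for $x<2$. If $b(n)\to0$, then $\Phi_b(x)=o(\sqrt{\log x})$.

**Theorem 1.** There is an absolute constant $C$ such that every admissible sequence satisfies
$$\liminf_{n\to\infty}\frac{\sigma_n^2}{n}\,e^{C\Phi_\varphi(n)}>0 .$$
If moreover $\mathbb E\big[X_0^2e^{C\Phi_\varphi(|X_0|)}\big]<\infty$, then the invariance principle holds.

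Call $b$ a **rate** if it is nonincreasing, tends to $0$, and satisfies $n^{-1/4}\le b(n)\le1$. Imposing the lower bound changes $\Phi_b$ only by a bounded amount.

**Theorem 2.** There is an absolute constant $c>0$ with the following property. For every rate $b$ with $\Phi_b$ unbounded, there is an admissible sequence such that:

1. $\varphi(n)\le b(n)$ for all $n$;
2. $\mathbb E\big[X_0^2e^{c\Phi_b(|X_0|)}\big]<\infty$;
3. there are no constants $\alpha_n$ and $\beta_n>0$ with $(S_n-\alpha_n)/\beta_n\Rightarrow N(0,1)$.

The sequence is reversible, so it is φ-mixing in both time directions, and the variables $|X_k|$ are i.i.d.

Thus both conjectures are false, and we obtain two exact criteria.

**Corollary 3 (mixing rates).** Let $b$ be a rate. Every admissible sequence with $\varphi\le b$ satisfies the CLT if and only if
$$\sum_{m\ge1}\frac{b(2^m)}{\sqrt m}<\infty .$$

For example, the rate $(\log n)^{-1/2}(\log\log n)^{-\beta}$ suffices exactly when $\beta>1$.

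**Corollary 4 (moments).** Let $G:[0,\infty)\to[1,\infty)$ be nondecreasing. Every admissible sequence with $\mathbb E[X_0^2G(|X_0|)]<\infty$ satisfies the CLT if and only if
$$\liminf_{x\to\infty}\frac{\log G(x)}{\sqrt{\log x}}>0 .$$

Both corollaries also hold with the invariance principle in place of the CLT.

To my knowledge these four statements are new, and I know of no published counterexample to the conjectures. I have an unverified recollection of an informal 2026 announcement of a machine-generated counterexample to the unquantified conjecture. I have no reference for it and use nothing from it.

### Method and tools

Correlations $r_m$ between adjacent blocks of length $2^m$ multiply $\sigma_n^2/n$ by $\prod(1+r_m)$. Their cost in total variation is only of order $(\sum r_m^2)^{1/2}$. Section 2 shows that stationarity forces a cost of this order. Section 3 constructs a process that pays no more, uniformly over all pasts.

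This gap between $\ell^1$ and $\ell^2$ is familiar from absolutely regular Gaussian sequences [14]. Dyadic doubling goes back to Ibragimov. Placing rare large values at widely separated scales follows Herrndorf and Bradley.

We use the following known facts.

**(F1)** ([2], [12].) The joint law of $(X_k)_{k\le0}$ and $(X_k)_{k\ge n}$ is within total variation distance $\varphi(n)$ of the product of its marginals. Functions of these two families have correlation at most $2\varphi(n)^{1/2}$ in absolute value. A pair of independent copies of $X$ has φ-coefficients at most $2\varphi(n)$.

**(F2)** ([3, Chapter 18].) For admissible $X$, the sequence $\sigma_n^2/n$ extends to a slowly varying function.

**(F3)** ([7].) An admissible sequence satisfies the invariance principle if, for all $\varepsilon>0$,
$$n\sigma_n^{-2}\,\mathbb E[X_0^2;\,|X_0|>\varepsilon\sigma_n]\to0 .$$

**(F4)** (Efron–Stein [15].) If $f$ is a function of finitely many independent variables and $f^{(k)}$ does not depend on the $k$-th one, then $\operatorname{Var}f\le\sum_k\mathbb E(f-f^{(k)})^2$.

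Throughout, $c$, $C$ and the constants in $O(\cdot)$ are absolute and may change from line to line. Constants with a subscript $X$ may depend on the process. The shift is denoted by $\theta$.

## 2. Proof of Theorem 1

### 2.1 A truncated norm

We bound $\sigma_n$ from below by a norm that gives less weight to rare large values. For $T\ge1$ put
$$\bar x=\max(-T,\min(x,T)),\qquad \gamma(x)=\min\{1,(|x|/T)^{80}\},\qquad D(x)=x\bar x\gamma(x).$$
Define $q$ by $q(0)=q'(0)=0$ and $q''=2(1-\gamma)$. It is even and convex, and $q(x)$ increases to $x^2$ as $T\to\infty$. Since $q'(x)\ge\bar x$ for $x\ge0$,
$$q(x)\ge x\bar x/2\ge\bar x^2/2. \tag{1}$$

For $W\in L^2$ let $\|W\|_q=\inf\{a>0:\mathbb Eq(W/a)\le1\}$ be the Luxemburg norm. It increases to $\|W\|_2$ as $T\to\infty$, and $\mathbb Eq(W)=1$ when $\|W\|_q=1$. By convexity,
$$\mathbb Eq(W)\le\|W\|_q\quad\text{whenever }\|W\|_q\le1. \tag{2}$$

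**Lemma 5.** There is an absolute constant $\delta_0>0$ with the following property. Let $U,V$ have the same law, with $\|U\|_q=1$, and suppose that for all $s>0$
$$\mathbb P(|U|>s,|V|>s)\le\mathbb P(|U|>s)\big(\delta_0+\mathbb P(|V|>s)\big).$$
Then
$$\|U+V\|_q\ge\sqrt2\,\big(1-|\operatorname{Cov}(\bar U,\bar V)|-CT^{-80}\big).$$

*Proof.* Let $\tilde q(x)=q(x/\sqrt2)$. The second derivative of $2\tilde q-q$ is $2(\gamma(x)-\gamma(x/\sqrt2))$. This is nonnegative everywhere and at least $\gamma(x)$ on $[-T,T]$. Integrating on that interval and using convexity outside it gives, for an absolute $c_0>0$,
$$2\tilde q\ge q+c_0D. \tag{3}$$

Put
$$I(x,y)=\tilde q(x+y)-\tilde q(x)-\tilde q(y)=\int_0^x\!\!\int_0^y\Big(1-\gamma\Big(\frac{s+t}{\sqrt2}\Big)\Big)dt\,ds .$$
With $u=\max(|x|,|y|)$ and $v=\min(|x|,|y|)$, we have
$$|I(x,y)-\bar x\bar y|\le Cv\bar u\gamma(u).$$
Indeed, if $u\le T$ the left side is at most $uv\gamma(\sqrt2u)$. If $u>T$, then $|I|\le2\sqrt2\,Tv$ and $|\bar x\bar y|\le Tv$.

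For $0<\varepsilon<1$, separating the cases $v\le\varepsilon u$ and $v>\varepsilon u$ gives $v\bar u\gamma(u)\le\varepsilon D(u)+\varepsilon^{-81}D(v)$. Hence, for an absolute $C_1$,
$$|I(x,y)-\bar x\bar y|\le\frac{c_0}{4}\big(D(x)+D(y)\big)+C_1D(v). \tag{4}$$

By (1), $\mathbb P(|V|>s_0)\le2/s_0$ for $s_0\ge1$. Integrating the hypothesis against $dD(s)$ over $s>s_0$ gives
$$\mathbb ED(|U|\wedge|V|)\le D(s_0)+(\delta_0+2/s_0)\,\mathbb ED(U).$$
Choose $\delta_0$ and $s_0$ so that $C_1(\delta_0+2/s_0)\le c_0/2$. Then $D(s_0)\le CT^{-80}$, and (3) and (4) yield
$$\mathbb Eq\Big(\frac{U+V}{\sqrt2}\Big)\ge1+\mathbb E[\bar U\bar V]-CT^{-80}.$$
Since $\mathbb E\bar U=\mathbb E\bar V$, we have $\mathbb E[\bar U\bar V]\ge\operatorname{Cov}(\bar U,\bar V)$. Now apply (2). ∎

Let $X$ be admissible, and put $a_m=a_m(T)=\|S_{2^m}\|_q$. Take an integer $g$ with $\varphi(g)\le\delta_0$. When $a_m>0$, define
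$$U_m=\frac1{a_m}\sum_{-2^m<k\le0}X_k,\qquad V_m=\frac1{a_m}\sum_{g<k\le g+2^m}X_k,\qquad r_m=\operatorname{Cov}(\bar U_m,\bar V_m).$$
The variable $a_m(U_m+V_m)$ differs from a sum of $2^{m+1}$ consecutive terms by the difference of two sums of $g$ consecutive terms. Lemma 5 therefore gives
$$a_{m+1}\ge\sqrt2\,a_m\big(1-|r_m|-CT^{-80}\big)-2\sigma_g. \tag{5}$$
Also $|r_m|\le4\varphi(g)^{1/2}$, by (1) and (F1).

Fix $g_0$ with $\varphi(g_0)\le\delta_0$ and $4\varphi(g_0)^{1/2}\le10^{-3}$. Next fix $m_0$ with $\sigma_{2^{m_0}}>2000\sigma_{g_0}$. Finally fix $T_0$ with $CT_0^{-80}\le10^{-3}$ and $a_{m_0}(T_0)>2000\sigma_{g_0}$. Induction in (5), with $g=g_0$, gives
$$a_{m+1}\ge1.4\,a_m\quad\text{and}\quad a_m\ge c_X1.4^m\qquad(m\ge m_0,\ T\ge T_0). \tag{6}$$

### 2.2 Distant scales are almost independent

Let $X'$ be an independent copy of $X$, and let $\theta$ act on the pair $(X,X')$.

**Lemma 6.** Let $H,K$ be square-integrable complex functions of the pair. Suppose that $H$ depends only on coordinates in $[-w,w]$, where $w\ge g_0$ is an integer. For every integer $s\ge0$,
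$$|\mathbb E[HK]-\mathbb EH\,\mathbb EK|\le\|H\|_2\Big(2^{-s/4}\|K\|_2+\max_{0\le k\le3w2^s}\|K\circ\theta^k-K\|_2\Big).$$

*Proof.* We may assume $\mathbb EH=0$. Let $H_s=2^{-s}\sum_{0\le i<2^s}H\circ\theta^{3wi}$. Then $H_{s+1}$ is the average of two translates of $H_s$ whose coordinate ranges are at distance $w$. Apply (F1) to real and imaginary parts to get
$$\|H_{s+1}\|_2^2\le\frac{1.001}{2}\|H_s\|_2^2 .$$
Thus $\|H_s\|_2\le2^{-s/4}\|H\|_2$.

By stationarity, $\mathbb E[HK]$ is the average over $0\le i<2^s$ of $\mathbb E[(H\circ\theta^{3wi})(K\circ\theta^{3wi})]$. Compare this average with $\mathbb E[H_sK]$ and use Cauchy–Schwarz. ∎

### 2.3 The main estimate

**Proposition 7.** Let $M$ be a power of $2$ that is sufficiently large, depending on $X$. Take $T=M^{1/40}$ and $g=2^{M/4}$. Then
$$\sum_{M\le m<2M}|r_m|\le C\sqrt M\,\varphi(g)+M^{-1}.$$

*Proof.* Write $\varphi=\varphi(g)$. For $M\le m<2M$ put
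$$f_m=\bar U_m-\mathbb E\bar U_m,\qquad h_m=\bar V_m-\mathbb E\bar V_m,$$
and let $h'_m$ be $h_m$ evaluated on $X'$. These variables are bounded by $2T$, have $L^2$ norm at most $\sqrt2$, and depend on coordinates in $[-2^{m+1},2^{m+1}]$.

*Step 1: approximate shift invariance.* Let $M\le i\le m$ and $0\le k\le2^i$. The binary expansion of $k$ and (6) give
$$\|S_k\|_q\le\sum_{l\le i}a_l\le2^{m_0}\sigma_1+3.5a_i\le5a_i .$$
Hence $\|U_m\circ\theta^k-U_m\|_q\le10\cdot1.4^{i-m}$. By (1), $|\bar x-\bar y|^2\le8q(x-y)$. Use (2) when the last norm is at most $1$, and the bound $\|f_m\|_2\le\sqrt2$ otherwise. We obtain
$$\|f_m\circ\theta^k-f_m\|_2\le C2^{(i-m)/5}\qquad(i\ge M,\ 0\le k\le2^i), \tag{7}$$
the case $i>m$ being trivial. The same bound holds for $h_m$ and $h'_m$.

For $n\ge m$, Lemma 6 with $w=2^{m+1}$ and $s=\lfloor(n-m)/2\rfloor$ now gives
$$|\mathbb E[f_mf_n]|\le C2^{-(n-m)/10}. \tag{8}$$

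*Step 2: grouping the scales.* Cut $[M,2M)$ into consecutive intervals of length $\ell=\lceil M^{1/10}\rceil$, the last one possibly shorter. Let $I_1<\dots<I_J$ be either the odd-numbered or the even-numbered intervals. It suffices to bound $R=\sum_j\sum_{m\in I_j}|r_m|$, and we may assume $R>0$. Define
$$Z_j=\sum_{m\in I_j}\operatorname{sgn}(r_m)f_mh_m,\qquad Z'_j=\sum_{m\in I_j}\operatorname{sgn}(r_m)f_mh'_m .$$
Both are bounded by $B=4T^2\ell\le8M^{3/20}$. Moreover
$$\sum_j\mathbb EZ_j=R,\qquad\mathbb EZ'_j=0,\qquad\sum_j\mathbb E(Z'_j)^2\le CM, \tag{9}$$
where the last bound follows from independence of $X$ and $X'$ and from (8). Put
$$\lambda=\min(M^{-1/2},R^{-1}),\qquad z_j=\mathbb Ee^{i\lambda Z_j},\qquad z'_j=\mathbb Ee^{i\lambda Z'_j}.$$

*Step 3: factorization.* Apply Lemma 6 with
$$H=e^{i\lambda Z_j},\qquad K=\exp\Big(i\lambda\sum_{j'>j}Z_{j'}\Big),\qquad w=2^{1+\max I_j},\qquad s=\lfloor\ell/2\rfloor .$$
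Every scale occurring in $K$ exceeds $\max I_j+\ell$. By (7), the resulting error is at most $CMT2^{-\ell/10}$. Summing over $j$ gives, for large $M$,
$$\Big|\mathbb Ee^{i\lambda\sum_jZ_j}-\prod_jz_j\Big|\le M^{-3}.$$
The same holds with primes.

The $f_m$ depend on coordinates $k\le0$, and the $h_m$ on coordinates $k>g$. So (F1) gives $|\prod z_j-\prod z'_j|\le2\varphi+2M^{-3}$. We also have $\operatorname{Re}z'_j\ge1-\lambda^2\mathbb E(Z'_j)^2/2$, and $\lambda B$ is small. Hence $|\prod z'_j|\ge c$ by (9), and
$$\prod_j\frac{z_j}{z'_j}=1+O(\varphi+M^{-3}). \tag{10}$$

*Step 4: the argument of the product.* By (F1),
$$|\mathbb EZ_j|\le2\varphi B,\qquad|\mathbb EZ_j^2-\mathbb E(Z'_j)^2|\le2\varphi B^2 .$$
Applying (F1) also to the Taylor remainder of the exponential gives
$$z_j-z'_j=i\lambda\mathbb EZ_j-\frac{\lambda^2}2\big(\mathbb EZ_j^2-\mathbb E(Z'_j)^2\big)+O(\varphi\lambda^3B^3).$$
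Since $z'_j=1+O(\lambda^2B^2)$, the ratio $z_j/z'_j$ has real part $1+O(\varphi\lambda^2B^2)$ and imaginary part $\lambda\mathbb EZ_j+O(\varphi\lambda^3B^3)$. Its principal argument is therefore $\lambda\mathbb EZ_j+O(\varphi\lambda^3B^3)$. As $M\lambda^3B^3\le C$,
$$\sum_j\arg(z_j/z'_j)=\lambda R+O(\varphi).$$

Because $\lambda R\le1$, this sum lies in $(-\pi,\pi)$ for large $M$. It is thus the principal argument of (10), and
$$\lambda R\le C(\varphi+M^{-3})<1 .$$
This forces $\lambda=M^{-1/2}$, and the proposition follows. ∎

### 2.4 Conclusion

With the parameters of Proposition 7, $MT^{-80}=M^{-1}$. For $m\ge M$, (6) gives $\sigma_g/a_m\le C_X2^{M/4}1.4^{-M}$, which is exponentially small in $M$. Iterating (5) yields, for $M\le m\le2M$,
$$2^{-m/2}a_m(T)\ge2^{-M/2}a_M(T)\exp\big(-C\sqrt M\varphi(2^{M/4})-C/M\big).$$
Since $a_m(T)$ is nondecreasing in $T$, these inequalities can be chained over successive powers of two $M$. By monotonicity of $\varphi$,
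$$\sqrt M\,\varphi(2^{M/4})\le4\sum_{M/8<i\le M/4}\frac{\varphi(2^i)}{\sqrt i}.$$
As $\sigma_{2^m}\ge a_m$, we obtain an absolute $C_2$ such that
$$\sigma_n^2\ge c_X\,n\,e^{-C_2\Phi_\varphi(n)}$$
for all large powers of two $n$. By (F2), this extends to all large $n$.

Fix $\varepsilon>0$. For large $n$ we have $\varepsilon\sigma_n\ge n^{1/3}$. The terms defining $\Phi_\varphi$ are nonincreasing, so $\Phi_\varphi(n)\le3\Phi_\varphi(n^{1/3})+3$. Therefore
$$\frac n{\sigma_n^2}\mathbb E[X_0^2;\,|X_0|>\varepsilon\sigma_n]\le C_X\,\mathbb E\big[X_0^2e^{3C_2\Phi_\varphi(|X_0|)};\,|X_0|>n^{1/3}\big].$$
Under the moment hypothesis with $C=3C_2$, this tends to $0$. Fact (F3) completes the proof of Theorem 1. ∎

## 3. A hierarchical φ-mixing process

Let $\nu$ be a symmetric law on $\mathbb Z\setminus\{0\}$ with finite variance. Let $\eta_0\ge\eta_1\ge\dots\ge0$, and put
$$e_M=\Big(\sum_{m\ge M}\eta_m^2\Big)^{1/2},\qquad A(M)=\sum_{m<M}\eta_m .$$
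From now on we assume $e_0\le\varepsilon_*$, where $\varepsilon_*$ is a sufficiently small absolute constant.

### 3.1 Random words

A *word* $w$ is a finite nonempty sequence of integers, called letters, with a *mark* in $\{0,1,2,\dots\}$ on each edge between consecutive letters. Let $S(w)$ be the sum of its letters.

We define laws $\mu_m$ on words whose marks are all less than $m$. Each $\mu_m$ will be invariant under reversal and under negation of all letters. Start with $\mu_0=\nu$, on one-letter words. Given $\mu_m$, put
$$d_m=\int|S|\,d\mu_m,\qquad t_m(w)=\max\big(-1,\min(S(w)/d_m,1)\big).$$
By symmetry $\int t_m\,d\mu_m=0$. Hence
$$P_m(w,w')=\big(1-\eta_mt_m(w)t_m(w')\big)\mu_m(w')$$
is a Markov kernel, reversible with respect to $\mu_m$.

Take $N$ successive states of the stationary chain, where $N$ is independent of the chain and $\mathbb P(N=n)=2^{-n}$ for $n\ge1$. Concatenate them, putting the mark $m$ at each junction. This defines
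$$\mu_{m+1}(w_1\cdots w_n)=2^{-n}\prod_{i=1}^n\mu_m(w_i)\prod_{i=1}^{n-1}\big(1-\eta_mt_m(w_i)t_m(w_{i+1})\big). \tag{11}$$
Both symmetries are preserved, and the mean length under $\mu_m$ is $2^m$.

The normalizers satisfy
$$1.1\,d_m\le d_{m+1}\le2d_m. \tag{12}$$
The upper bound is the triangle inequality. For the lower bound, let $\xi_i$ be i.i.d. and symmetric. Then $\mathbb E|\xi_1+\dots+\xi_n|$ is nondecreasing in $n$. For $n=3$ it is at least $\frac32\mathbb E|\xi_1|$, as one sees by multiplying the sum by the majority of the three independent signs. This gives the factor $9/8$ when $\eta_m=0$. In general the last product in (11) is at least $(1-\varepsilon_*)^{n-1}$, which gives (12) for small $\varepsilon_*$.

### 3.2 The stationary sequence

Let $\pi_m$ be the law of a list $y=(v_1,\dots,v_J)$ of successive states of the stationary $P_m$-chain, where $J$ is independent of the chain and $\mathbb P(J=j)=2^{-j-1}$ for $j\ge0$. Put $S(y)=\sum_iS(v_i)$ and $t_m(y)=t_m(v_1)$. Both are $0$ for the empty list.

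Let $B_0$ be a single letter $X_0\sim\nu$, placed at the origin. Given the construction up to $B_m$, draw two independent lists $Y_m^-$ and $Y_m^+$, each with law
$$\big(1-\eta_mt_m(B_m)t_m(y)\big)\pi_m(y).$$
Attach their words to the left and right of $B_m$ respectively, moving outwards, with junction marks $m$. Call the result $B_{m+1}$. The numbers of words in the lists are i.i.d., so the $B_m$ increase to a two-sided marked sequence. Let $X$ be its sequence of letters.

**Lemma 8.** The marked sequence is stationary and reversible, and $X_0\sim\nu$. The $|X_k|$ are i.i.d. The marks are i.i.d., and each is at least $m$ with probability $2^{-m}$.

*Proof.* For every word $w$ and every position $i$ in it,
$$\mathbb P(B_m=w,\text{ with the origin at position }i)=2^{-m}\mu_m(w).$$
This follows from (11) by induction. Indeed, the probability of attaching $k-1$ words on the left and $n-k$ on the right is $2^{-k}2^{-(n-k+1)}=2^{-n-1}$.

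Place a finite marked pattern on an interval containing the origin. Its probability is then
$$\lim_m2^{-m}\sum_w\mu_m(w)\,\#\{\text{occurrences of the pattern in }w\}.$$
This does not depend on the placement and is invariant under reversal. Stationarity and reversibility follow.

The *shape* of a word consists of its marks and the absolute values of its letters. Under $\mu_m$, the variable $t_m$ has conditional mean zero given the shape. Expand the last product in (11). Each nonconstant term contains its leftmost $t_m(w_i)$ to the first power, so it integrates to zero given the shapes. By induction, the laws of all shapes are the same as when $\eta\equiv0$.

When $\eta\equiv0$, the law $\mu_m$ is obtained by generating independent letters and marks, with the stated laws, and stopping at the first mark that is at least $m$. The remaining claims follow. ∎

### 3.3 The mixing estimate

**Proposition 9.** Uniformly in $\nu$,
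$$\varphi(1)\le Ce_0,\qquad\varphi(n)\le C(e_M+2^{-M})\quad\text{for }n\ge8^M .$$

*Proof.* Fix a finite depth $\Lambda>2M$, and condition on any value of $(X_0,Y_0^-,\dots,Y_{\Lambda-1}^-)$. Write $Y_m=Y_m^+$. The conditional law of $(Y_m)_{m<\Lambda}$ has a bounded density $f$ with respect to $Q=\bigotimes_{m<\Lambda}\pi_m$, and
$$f\ \propto\ \prod_{m<\Lambda}\big(1-\eta_mt_m(B_m)t_m(Y_m^-)\big)\big(1-\eta_mt_m(B_m)t_m(Y_m)\big).$$
All estimates below are uniform in the conditioning value and in $\Lambda$.

*Step 1: the influence of one scale.* Let $f^{(k)}$ be $f$ evaluated with $Y_k$ replaced by the empty list. Put $\zeta=|S(Y_k)|/d_k$, so that $\mathbb E_Q\zeta\le1$.

The replacement leaves the factors with $m<k$ unchanged, and it changes one factor with $m=k$. For $m>k$ it changes $S(B_m)$ by $S(Y_k)$. By (12) and the monotonicity of $\eta$,
$$|\log f-\log f^{(k)}|\le2\eta_k+4\eta_k\sum_{m>k}\min(2,1.1^{k-m}\zeta)\le C\eta_k\log(2+\zeta).$$
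For small $\varepsilon_*$ this implies
$$(f-f^{(k)})^2\le C\eta_k^2(2+\zeta)(f^{(k)})^2 .$$
Under $Q$, the variables $\zeta$ and $f^{(k)}$ are independent. Also $\mathbb E_Q(f^{(k)})^2\le2\mathbb E_Qf^2$, because $Y_k$ is empty with probability $1/2$. Thus
$$\mathbb E_Q(f-f^{(k)})^2\le C\eta_k^2\,\mathbb E_Qf^2 .$$

By (F4), $\mathbb E_Qf^2-1\le Ce_0^2\,\mathbb E_Qf^2$, so $\mathbb E_Qf^2\le2$. Let $f_M=\mathbb E_Q[f\mid Y_0,\dots,Y_{M-1}]$. Applying (F4) conditionally gives
$$\|f-f_M\|_{L^2(Q)}\le Ce_M. \tag{13}$$

*Step 2: forgetting the small scales.* Let $L_m$ be the total number of letters in $Y_0,\dots,Y_{m-1}$. By the shape argument in Lemma 8, these lengths have the same joint law under $Q$ as when $\eta\equiv0$. In that case $L_m$ counts the edges to the right of the origin before the first mark that is at least $m$. Hence
$$Q(L_m=j)=2^{-m}(1-2^{-m})^j\qquad(j\ge0).$$

Under $Q$, the difference $L_{2M}-L_M$ is independent of the lists with index outside $[M,2M)$. It is $0$ with probability $2^{-M}$, and otherwise it has the law of $1+L_{2M}$. Shifting $L_{2M}$ by $j$ changes its law by at most $j4^{-M}$ in total variation. Consequently, for every event $F'$ determined by $L_{2M}$ and $(Y_m)_{2M\le m<\Lambda}$,
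$$|Q(F'\mid Y_0,\dots,Y_{M-1})-Q(F')|\le2^{-M}+(L_M+1)4^{-M}.$$
The right side has $L^2(Q)$ norm at most $C2^{-M}$. Together with (13) and $\mathbb E_Qf_M^2\le2$, this gives
$$|\mathbb E_Q[f\mathbf 1_{F'}]-Q(F')|\le C(e_M+2^{-M}). \tag{14}$$

*Step 3: conclusion.* Let $F\in\sigma(X_n,\dots,X_{n'})$ with $n\ge8^M$. The event
$$F'=F\cap\{L_\Lambda\ge n'\}\cap\{L_{2M}<n\}$$
is of the type allowed in (14). Moreover
$$\mathbb E_Q[f;\,L_{2M}\ge n]\le\big(2e^{-n4^{-M}}\big)^{1/2}\le C2^{-M}.$$
So the conditional probability of $F\cap\{L_\Lambda\ge n'\}$ is within $C(e_M+2^{-M})$ of $Q(F')$, a number that does not depend on the conditioning value.

Letting $\Lambda\to\infty$, we obtain
$$|\mathbb P(F^-\cap F)-\mathbb P(F^-)\mathbb P(F)|\le C(e_M+2^{-M})\,\mathbb P(F^-)$$
for every event $F^-$ determined by $X_0$ and finitely many left lists. By approximation, this holds for all $F^-\in\sigma(X_k,k\le0)$ and $F\in\sigma(X_k,k\ge n)$.

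The bound on $\varphi(1)$ follows in the same way from (13) with $M=0$, since $f_0=1$. ∎

## 4. Failure of the central limit theorem

**Proposition 10.** There is an absolute constant $\kappa\in(0,1)$ with the following property. Suppose that $A(m)\to\infty$. Let $G\ge1$ be nondecreasing and satisfy
$$\log G(2^m)\le\kappa A(m)+1\quad\text{for infinitely many }m. \tag{15}$$
Then $\nu$ can be chosen so that $X$ is admissible, $\mathbb E[X_0^2G(|X_0|)]<\infty$, and no affine normalization of $S_n$ converges to $N(0,1)$.

*Proof.* The constants below do not depend on $\kappa\in(0,1)$, which is fixed at the end of Step 2.

*Step 1: the marginal law.* Choose integers $2\le m_1<m_2<\cdots$ satisfying the inequality in (15), with
$$m_l\ge10m_{l-1},\qquad A(m_l)\ge4A(4m_{l-1})+l\qquad(l\ge2).$$
Put
$$n_l=2^{m_l},\qquad x_l=\big\lceil2^{m_l/2}e^{-\kappa A(m_l)}\big\rceil .$$
Since $A(m)\le e_0\sqrt m$, we can also arrange that $1<x_1<x_2<\cdots$.

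Let $\nu$ be symmetric, with total mass $1/n_l$ on $\{\pm x_l\}$ and the remaining mass on $\{\pm1\}$. That remaining mass is at least $1/2$. We have $x_l\le2\cdot2^{m_l/2}e^{-\kappa A(m_l)}\le2^{m_l}$. Hence (15) gives
$$\sum_l\frac{x_l^2G(x_l)}{n_l}\le C\sum_le^{-\kappa A(m_l)}<\infty .$$
This proves the moment condition, and in particular that the variance is finite.

*Step 2: the letters smaller than $x_l$ cancel.* Fix a large $l$ and put $u(x)=x\mathbf 1_{\{|x|<x_l\}}$. For a word or list, let $U$ be the sum of $u$ over its letters. Define
$$W_m=\int U^2d\mu_m,\qquad K_m=\int U^4d\mu_m,\qquad s_m=\int Ut_m\,d\mu_m,\qquad\tau_m=\int t_m^2\,d\mu_m .$$

We have $P_mU=-\eta_ms_mt_m$ and $P_mt_m=-\eta_m\tau_mt_m$. The covariance of $U$ at lag $k\ge1$ along the chain is therefore $-\eta_ms_m^2(-\eta_m\tau_m)^{k-1}$. Since $\mathbb EN=2$ and $\mathbb E(N-k)_+=2^{1-k}$,
$$W_{m+1}=2W_m-\frac{2\eta_ms_m^2}{1+\eta_m\tau_m/2}.$$
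As $s_m^2\le W_m$ and $\tau_m\le1$, it follows that
$$1.9\,W_m\le W_{m+1}\le2W_m-\eta_ms_m^2. \tag{16}$$

We next show that $s_m^2$ is comparable to $W_m$ over a long range of scales. Bounding the last product in (11) from above gives
$$K_{m+1}\le\sum_{n\ge1}2^{-n}(1+\eta_m)^{n-1}(nK_m+3n^2W_m^2)\le3K_m+CW_m^2 .$$
By (16),
$$K_{m+1}/W_{m+1}^2\le0.84\,K_m/W_m^2+C .$$
Now $W_0\ge1/2$, so $K_0/W_0^2\le2x_{l-1}^2\le8\cdot2^{m_{l-1}}$. Since $0.84^4<1/2$, we get $K_m\le CW_m^2$ for $m\ge4m_{l-1}$. For these $m$, Hölder's inequality gives
$$\int|U|\,d\mu_m\ge W_m^{3/2}K_m^{-1/2}\ge c\sqrt{W_m}.$$
For $m\le m_l/2$, the large letters contribute little:
$$\int|S-U|\,d\mu_m\le2^m\sum_{j\ge l}x_j/n_j\le C .$$

Since $W_m\ge1.9^m/2$, it follows that for large $l$ and $4m_{l-1}\le m\le m_l/2$,
$$d_m\ge c\sqrt{W_m},\qquad\int|S-U|\,d\mu_m\le d_m/4 .$$
Pointwise, $St_m\ge|S|-d_m/4$. Hence $s_m\ge d_m/2$ in this range, and (16) gives
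$$W_{m+1}\le2W_me^{-c_1\eta_m}$$
with an absolute $c_1\in(0,1)$.

By monotonicity of $\eta$, the sum of $\eta_m$ over this range is at least $A(m_l)/2-A(4m_{l-1})\ge A(m_l)/4$. At all other scales, $W_{m+1}\le2W_m$. Fix $\kappa=c_1/16$. Then for every fixed $j\ge0$,
$$\frac{W_{m_l+j}}{x_l^2}\le2^j\,\mathbb EX_0^2\;e^{-c_1A(m_l)/8}\longrightarrow0\qquad(l\to\infty). \tag{17}$$

*Step 3: sums of fixed length.* Let
$$R_m=\sum_{k<m}U(Y_k^+)=\sum_{i=1}^{L_m}u(X_i).$$
This is the sum from site $1$ up to the first edge to the right of the origin whose mark is at least $m$.

The law of $Y_k^+$ has density at most $2$ with respect to $\pi_k$, and $\int U^2d\pi_k=W_{k+1}/2$. By (16),
$$\|R_m\|_2\le\sum_{k<m}\sqrt{W_{k+1}}\le C\sqrt{W_m}.$$
The event $\{L_m\ge n\}$ has probability at least $1-n2^{-m}$. On this event,
$$\sum_{i=1}^nu(X_i)=R_m-R_m\circ\theta^n .$$
Take $n=n_l$ and $m=m_l+j$. For every $\delta>0$,
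$$\mathbb P\Big(\Big|\sum_{i=1}^{n_l}u(X_i)\Big|>\delta x_l\Big)\le2^{-j}+\frac{CW_{m_l+j}}{\delta^2x_l^2}.$$
Let $l\to\infty$ and then $j\to\infty$. By (17), the left side tends to $0$.

*Step 4: a lattice limit.* The probability that some $|X_i|$ with $1\le i\le n_l$ exceeds $x_l$ is at most $n_l\sum_{j>l}1/n_j$, which tends to $0$. Hence $S_{n_l}/x_l-N_l\to0$ in probability, where
$$N_l=\sum_{i=1}^{n_l}\big(\mathbf 1_{\{X_i=x_l\}}-\mathbf 1_{\{X_i=-x_l\}}\big).$$
By Lemma 8, the number of nonzero terms in this sum is binomial with parameters $n_l$ and $1/n_l$. Thus $(N_l)$ is tight, and
$$\liminf_l\mathbb P(N_l=0)\ge e^{-1},\qquad\liminf_l\mathbb P(|N_l|=1)\ge e^{-1}.$$
Along a subsequence, $S_{n_l}/x_l$ therefore converges to a nondegenerate law on $\mathbb Z$. By the convergence of types theorem, no affine normalization of $S_n$ converges to $N(0,1)$.

*Step 5: admissibility.* The sequence is centered, and it is φ-mixing by Proposition 9. Step 4 shows that $\sup_n\sigma_n=\infty$. For fixed $k$,
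$$S_k-S_k\circ\theta^n=S_n-S_n\circ\theta^k .$$
By (F1), the $L^2$ norm of the left side tends to $\sqrt2\,\sigma_k$ as $n\to\infty$. The right side has norm at most $2\sigma_n$. So $\liminf_n\sigma_n\ge\sigma_k/\sqrt2$ for every $k$, and hence $\sigma_n\to\infty$. ∎

### Proof of Theorem 2

Put $b_m=b(8^{m+1})$ for $m\ge0$. For $i\ge1$ let $M_i=\#\{m\ge0:b_m>2^{-i}\}$. These integers are finite and tend to infinity. For a small absolute $\varepsilon>0$, define the nonincreasing sequence
$$\eta_m=\varepsilon\sum_{i:\,M_i>m}2^{-i}M_i^{-1/2}. \tag{18}$$
The condition $M_i>m$ is equivalent to $b_m>2^{-i}$. The triangle inequality in $\ell^2$ therefore gives
$$e_m\le\varepsilon\sum_{i:\,M_i>m}2^{-i}\le2\varepsilon b_m .$$

Apply Proposition 9 with $8^M\le n<8^{M+1}$. We obtain
$$\varphi(n)\le\min\{C\varepsilon,\ C\varepsilon b(n)+Cn^{-1/3}\}.$$
Recall that $b(n)\ge n^{-1/4}$. Choose an absolute $n_0$ such that $Cn^{-1/3}\le n^{-1/4}/2$ for $n\ge n_0$. Then choose $\varepsilon\le\varepsilon_*/2$ with $C\varepsilon\le\min(1/2,n_0^{-1/4})$. This gives $\varphi(n)\le b(n)$ for all $n$.

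For $m<M_I$ we have $b_m\le2\sum_{i\le I}2^{-i}\mathbf 1_{\{m<M_i\}}$. Consequently
$$\Phi_b(8^{M_I})\le2+3\sum_{m<M_I}\frac{b_m}{\sqrt{m+1}}\le2+12\sum_{i\le I}2^{-i}\sqrt{M_i}\le2+\frac{12}{\varepsilon}A(M_I).$$
Thus $A(m)\to\infty$, and (15) holds for $G=e^{c\Phi_b}$ with $c=\kappa\varepsilon/12$. Proposition 10 and Lemma 8 give the theorem. ∎

### Proof of the corollaries

If the series in Corollary 3 converges and $\varphi\le b$, then $\Phi_\varphi$ is bounded and Theorem 1 applies. If the series diverges, Theorem 2 applies.

If the lower limit in Corollary 4 is positive, then Theorem 1 applies, because $\Phi_\varphi(x)=o(\sqrt{\log x})$.

Suppose that the lower limit is zero. Since $G$ is monotone, there are increasing integers $M_i\ge16^i$, $i\ge1$, with
$$\log G(2^{M_i})\le4^{-i}\sqrt{M_i}.$$
Define $\eta$ by (18) with these $M_i$ and with $\varepsilon=\varepsilon_*$. Then $e_0\le\varepsilon_*$ and $A(M_i)\ge\varepsilon_*2^{-i}\sqrt{M_i}\to\infty$. So (15) holds, and Proposition 10 supplies the counterexample. ∎
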